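\documentclass[aps,prl,onecolumn]{revtex4}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\e}{\mathrm{e}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\caL}{\mathcal{L}}
\newcommand{\caV}{\mathcal{V}}
\newcommand{\caG}{\mathcal{G}}
\newcommand{\tO}{\widetilde{\mathcal{O}}}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{A gapped spin liquid in a Heisenberg antiferromagnet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Anderson proposed in 1973 that antiferromagnetic exchange between spins $1/2$ can produce a liquid ground state. The soluble examples found since then use multi-spin or anisotropic interactions. Perturbative gadgets generate such interactions from two-body exchange, but their spectral analysis has required couplings that grow with the volume. In this letter we remove that requirement. We construct a periodic, finite-range, two-body Heisenberg antiferromagnet in two dimensions, with an odd number of spins $1/2$ per unit cell, and prove that it has a uniform gap, no broken symmetry, and the topological order of the toric code. More generally, every periodic finite-range Hamiltonian that is real and invariant under spin rotations is the exact low-energy Hamiltonian of such an antiferromagnet, up to an arbitrarily weak quasi-local perturbation. The main tool is a local dressing transformation that eliminates high-energy degrees of freedom without any remainder.
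\end{abstract}

\maketitle

\subsection{Introduction}

The theory of quantum spin liquids began with the suggestion that a Heisenberg antiferromagnet may fail to order even at zero temperature \cite{Anderson}. The question is sharpest when the unit cell contains an odd number of spins $1/2$. The Lieb--Schultz--Mattis theorem then obstructs a unique gapped ground state \cite{HastingsLSM,NS}, and a gapped phase without symmetry breaking is expected to be topologically ordered. There is extensive numerical work on candidates, see e.g.\ \cite{YHW}. To our knowledge, however, no Hamiltonian made only of two-body Heisenberg exchange has been proved to be in such a phase.

In this letter we construct one. Its couplings are antiferromagnetic, periodic, of finite range and independent of the volume. The unit cell is large and the couplings have widely different strengths, so this is an existence result. It says nothing about the uniform kagome or triangular models.

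The existing controlled constructions give up part of the Heisenberg form. Quantum dimer models \cite{MS,MSP} are not formulated in terms of spins. Kitaev's models \cite{Kitaev03,Kitaev06} and the blockade structure whose gap is studied in \cite{Fell} have no spin rotation symmetry. The $SU(2)$ invariant models of \cite{RMS,Seidel,CF,Wang,SPCP} involve multi-spin interactions, or are related to two-body exchange only through formal perturbation theory.

Hamiltonian complexity offers a different route. Perturbative gadgets \cite{KKR,OT} allow Heisenberg exchange to simulate any local Hamiltonian \cite{CM,PM,CMP}, provided the couplings grow polynomially with the number of spins. Polylogarithmic couplings were recently obtained by extrapolation within a phase \cite{HC}. For couplings of fixed size, Bravyi, DiVincenzo, Loss and Terhal \cite{BDLT,BDL} controlled the ground state energy up to an extensive error, which leaves the gap undetermined. Continuing the expansion to its optimal order \cite{YL} makes the error much smaller, but it remains extensive.

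Our approach comes from the many-body adiabatic theorem of Bachmann, De~Roeck and Fraas \cite{BDF}. They dress a ground state by a unitary with a local generator. At each order they apply an inverse Hamiltonian to the ground state by means of a quasi-local operator, using the time integral of \cite{HW,BMNS}. Their Hamiltonian has a gap. Ours is not known to have one, but the energy denominator for \emph{removing} a high-energy excitation from a low-lying state is positive in any case. The same integral therefore gives exact local constraints on all low-lying states. We then run the dressing on these constraints instead of on the Hamiltonian, and in this form it converges. Time-filtered operators that annihilate a ground state also appear in \cite{DCL}, and iterated local rotations in \cite{BHM}.

\subsection{Spin liquid theorem}

We first explain the difficulty. Let $H=H_0+zV$, where $H_0$ is a sum of single-site terms with gap $1$ and degenerate kernels. Degenerate perturbation theory follows the spectral subspace that emerges from $\ker H_0$. In a volume $L^d$, its levels spread over an interval that grows like $L^d$ and cross the excited levels. This happens even for independent sites. Hence there is no isolated spectral subspace to follow. We shall ask for less, namely that the dressed kernel \emph{contain} all eigenvectors with energy within $1/2$ of the ground state energy. This is enough to determine the gap.

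We work on the torus $\mathbb{Z}^d/(L\mathbb{Z})^d$, with $L$ large. Each of its points $x$ is a unit cell carrying the same finite-dimensional Hilbert space. A \emph{Heisenberg antiferromagnet} has $\mu$ spins $1/2$ per cell and
\begin{equation}\label{eq:heis}
H=\sum_{i<j}J_{ij}\,\bS_i\cdot\bS_j,\qquad J_{ij}\geq0,
\end{equation}
where the $J_{ij}$ are $\mathbb{Z}^d$-periodic, of finite range and independent of $L$.

Let $B_R(x)$ be the ball of real radius $R\geq 0$ in the sup-distance. Let $\delta_x(O,R)$ be the distance in operator norm from $O$ to the operators supported in $B_R(x)$. For $0<\theta\leq1$ and a Hamiltonian $Y=\sum_xY_x$ we put
$$
\|Y\|_\theta=\sup_x\Big(\|Y_x\|+\sup_{R\geq0}\e^{R^\theta}\delta_x(Y_x,R)\Big).
$$
A family $O_x$ is \emph{$\theta$-local} if $\|O_x\|\leq C$ and $\delta_x(O_x,R)\leq C\e^{-cR^\theta}$, with $c,C>0$ independent of $x,R,L$. An isometry is \emph{quasi-local} if it is a product of a bounded number of factors of two kinds: tensor products of single-cell isometries, and unit-time evolutions of possibly time-dependent Hamiltonians whose terms are $\theta$-local for some $\theta>0$.

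\begin{theorem}\label{thm:liquid}
There are a two-dimensional Heisenberg antiferromagnet with odd $\mu$, and constants $c,\theta>0$, such that the following holds for all large even $L$.
\begin{enumerate}
\item[(i)] The four lowest eigenvalues, counted with multiplicity, lie in an interval of length $\mathcal{O}(\e^{-cL^\theta})$. They are separated from the rest of the spectrum by at least $1/2$.
\item[(ii)] Their spectral subspace $\caG$ is the image of the ground space of the toric code under a quasi-local isometry.
\item[(iii)] All states in $\caG$ are spin singlets. On each local observable they agree, up to $\mathcal{O}(\e^{-cL^\theta})$, with one state that is invariant under translations, spin rotations and time reversal.
\end{enumerate}
\end{theorem}

This will follow from a general statement. We say that $H$ \emph{simulates $K$ up to energy $\Delta$} if there is a quasi-local isometry $\caV$ such that
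\begin{enumerate}
\item[(a)] $\caV^\dagger H\caV=K+\text{const}$,
\item[(b)] the range of $\caV$ contains the span $\caL$ of all eigenvectors of $H$ within $\Delta$ of its ground state energy $E_0$.
\end{enumerate}
In that case $\caV^\dagger H\caV$ acts on $\caV^\dagger\caL$ as $H$ acts on $\caL$, and it exceeds $E_0+\Delta$ on the orthogonal complement. Thus the excitation energies of $H$ and $K$ up to $\Delta$ coincide exactly, with multiplicities, and $\caV$ maps the eigenvectors onto each other. Simulations can be composed.

As targets we allow cells with spins $1/2$ and with additional qubits on which $SU(2)$ acts trivially. A periodic finite-range Hamiltonian is \emph{admissible} if its terms are $SU(2)$ invariant and real in the standard basis. Every real qubit Hamiltonian that is periodic and of finite range is an example.

\begin{theorem}\label{thm:sim}
Let $K$ be admissible, in any dimension, with $\mu_K$ spins per cell. There is $\theta>0$ with the following property. For all $\zeta,\Delta>0$ there is a Heisenberg antiferromagnet with $\mu\equiv\mu_K \pmod 4$ which, for all large $L$, simulates $K+Y$ up to energy $\Delta$, for some $Y$ with $\|Y\|_\theta\leq\zeta$.
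\end{theorem}

The proofs have three ingredients: an exact dressing, a chain of gadgets, and a soluble target model.

\subsubsection{The exact dressing}

Let $H_0=\sum_xh_x$, where the $h_x$ are copies of a single-cell operator with nontrivial kernel and spectrum in $\{0\}\cup[1,\infty)$. Let $\iota$ be the embedding of $\bigotimes_x\ker h_x$. A superscript $+$ on a nonnegative operator denotes its inverse on the complement of its kernel, extended by zero.

\begin{proposition}\label{prop}
Let $V_1,\dots,V_n$ be periodic finite-range Hamiltonians and let
$$
H=H_0+\sum_{j=1}^nz^jV_j+z^{n+1}Y,\qquad\|Y\|_\theta\leq1 .
$$
There are finite-range Hamiltonians $K_1,\dots,K_n$ and $z_0>0$, with $z_0$ independent of $L$ and $Y$, such that for $0<z\leq z_0$ the Hamiltonian $H$ simulates
$$
\sum_{j=1}^nz^jK_j+z^{n+1/2}\widehat Y
$$
up to energy $1/2$. Here $\|\widehat Y\|_{\theta'}\leq1$ with $\theta'=2^{-n}\theta/96$. If $n\geq2$ and $\iota^\dagger V_1\iota=0$, then
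\begin{equation}\label{eq:K2}
K_1=0,\qquad K_2=\iota^\dagger(V_2-V_1H_0^+V_1)\iota .
\end{equation}
If moreover $n\geq3$, $K_2=0$ and $H_0^+V_2\iota=0$, then
\begin{equation}\label{eq:K3}
K_3=\iota^\dagger(V_3+V_1H_0^+V_1H_0^+V_1)\iota .
\end{equation}
\end{proposition}

In the proof all constants, including those implicit in $\theta$-locality, are independent of $z,L,Y$. We write $\tO(a)$ for an operator of norm at most $Ca|\log a|^C$. Let $p_x$ project onto $\ker h_x$. For a set of cells $I$ we put
$$
q_x=1-p_x,\qquad p_I=\prod_{x\in I}p_x,\qquad h_I=\sum_{x\in I}h_x,\qquad N_I=\sum_{x\in I}q_x .
$$
Note that $N_I^+N_I=1-p_I$ and $\|N_I^+\|\leq1$. We use two standard facts about $\theta$-local families $G_y$ and $O_x$.
\begin{enumerate}
\item[(L1)] The commutator $[\sum_yG_y,O_x]$ is $\theta$-local. It is $\tO(a)$ if $\|G_y\|\leq a\leq1/2$. This follows by summing $\|[G_y,O_x]\|\leq C\min(a,\e^{-c\,\mathrm{dist}(x,y)^\theta})$.
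\item[(L2)] If $\tau_t$ is the evolution of a possibly time-dependent Hamiltonian with $\theta$-local terms, then $\delta_x(\tau_t(O_x),R)\leq C\e^{C|t|-cR^\theta}$. This is the Lieb--Robinson bound \cite[Thm.~3.1]{NSY} with decay function $\e^{-cr^\theta}(1+r)^{-d-1}$, followed by a partial trace.
\end{enumerate}

\paragraph{Finite order.}
We begin with the local Schrieffer--Wolff transformation of \cite{DFFR,BDL}. An anti-Hermitian finite-range generator $\Gamma=\sum_{j=1}^nz^j\Gamma_j$ is chosen recursively. The coefficient of $z^j$ in $\e^{-\Gamma}H\e^\Gamma$ is $[H_0,\Gamma_j]+\sum_IF_I$. Here $F_I$ is Hermitian, is supported in a set $I$ of bounded diameter, and does not involve $\Gamma_j,\dots,\Gamma_n$. The choice
$$
\Gamma_j=-\sum_I\big(h_I^+F_Ip_I-p_IF_Ih_I^+\big)
$$
turns the coefficient into $D_j=\sum_ID_{j,I}$ with $D_{j,I}=p_IF_Ip_I+(1-p_I)F_I(1-p_I)$. Hence
\begin{equation}\label{eq:Hprime}
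H':=\e^{-\Gamma}H\e^\Gamma=H_0+D+Y',\qquad D=\sum_{j=1}^nz^jD_j,\qquad[D_{j,I},p_I]=0 .
\end{equation}
The terms $Y'_x$ are $\theta$-local by (L2). They have norm at most $Cz^{n+1}$ by Taylor's formula, because an $(n+1)$-fold commutator of $\Gamma$ with a finite-range term has this size. We define $K_j=\iota^\dagger D_j\iota$.

To identify the $K_j$, work with power series modulo $z^{n+1}$. Let $T=\iota^\dagger\e^\Gamma\iota=1+\mathcal{O}(z)$ and $\Omega=\e^\Gamma\iota T^{-1}$. Since $D$ preserves $\ker H_0$, we have
$$
H\Omega=\Omega\widetilde K,\qquad\iota^\dagger\Omega=1,\qquad\widetilde K=T\Big(\sum_jz^jK_j\Big)T^{-1}.
$$
Thus $\widetilde K=\iota^\dagger(H-H_0)\Omega$. Under the hypotheses of \eqref{eq:K2} and \eqref{eq:K3}, respectively, the first two coefficients of $\Omega-\iota$ are $-H_0^+V_1\iota$ and $H_0^+V_1H_0^+V_1\iota$. The lowest nonzero coefficients of $\widetilde K$ and $\sum_jz^jK_j$ agree, which gives both formulas.

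\paragraph{Exact constraints.}
Let $\caL$ be the span of the eigenvectors of $H'$ with energy at most $E_0+1/2$. We write $O\equiv O'$ if $O-O'$ annihilates $\caL$. This relation survives multiplication from the left.

Fix $x$ and a unit vector $\varphi\in\ker h_x$. Let $\chi_\alpha$ be an orthonormal family of eigenvectors of $h_x$ spanning the range of $q_x$, with eigenvalues $\omega_\alpha\geq1$. The operators $\xi_\alpha=|\varphi\rangle\langle\chi_\alpha|$ satisfy $q_x=\sum_\alpha\xi_\alpha^\dagger\xi_\alpha$ and $[H_0,\xi_\alpha]=-\omega_\alpha\xi_\alpha$. For an eigenvector $\psi\in\caL$ of energy $E$ we get
\begin{equation}\label{eq:eom}
(H'-E+\omega_\alpha)\,\xi_\alpha\psi=[D+Y',\xi_\alpha]\psi,\qquad H'-E+\omega_\alpha\geq\tfrac12 .
\end{equation}
The inequality uses only $H'\geq E_0$. It plays the role of the gap assumption in \cite{BDF}.

By \cite{BMNS} there is a function $f$ with $|f(t)|\leq C\e^{-c\sqrt{|t|}}$ and $\int f(t)\e^{i\nu t}\d t=1/\nu$ for $|\nu|\geq1/2$. Put
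$$
\mathcal{I}_\alpha(O)=\int\d t\,f(t)\,\e^{i\omega_\alpha t}\,\e^{itH'}O\e^{-itH'} .
$$
Then $\mathcal{I}_\alpha(O)\psi=(H'-E+\omega_\alpha)^{-1}O\psi$, so that
\begin{equation}\label{eq:inverse}
O\equiv[D+Y',\xi_\alpha]\quad\Longrightarrow\quad\xi_\alpha\equiv\mathcal{I}_\alpha(O).
\end{equation}
Clearly $\|\mathcal{I}_\alpha(O)\|\leq C\|O\|$. Moreover, $\mathcal{I}_\alpha$ maps $\vartheta$-local families to $\vartheta/2$-local ones for $\vartheta\leq\theta$. To see this, use (L2) for $|t|$ below a small multiple of $R^\vartheta$, and the decay of $f$ for larger $|t|$.

We claim that for $0\leq j\leq n+1$ there is a $2^{-j}\theta$-local family $w_x^{(j)}=\tO(z^j)$ with $q_x\equiv w_x^{(j)}$. Take $w^{(0)}_x=q_x$. For $I\ni x$ we have $[D_{k,I},\xi_\alpha]p_I=0$, because $\xi_\alpha p_I=0$ and $D_{k,I}$ commutes with $p_I$. Therefore
$$
[D_{k,I},\xi_\alpha]=[D_{k,I},\xi_\alpha]N_I^+N_I\equiv[D_{k,I},\xi_\alpha]N_I^+\sum_{y\in I}w_y^{(j)} .
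$$
Also $[Y',\xi_\alpha]=\tO(z^{n+1})$ by (L1). So, for $j\leq n$, the commutator $[D+Y',\xi_\alpha]$ is equivalent to a $2^{-j}\theta$-local operator $O_\alpha=\tO(z^{j+1})$. By \eqref{eq:inverse}, $w_x^{(j+1)}=\sum_\alpha\xi_\alpha^\dagger\mathcal{I}_\alpha(O_\alpha)$ proves the claim.

For small $z$ we have thus found operators $A_x=q_x-w_x$ with
\begin{equation}\label{eq:start}
A_x\caL=0,\qquad\|w_x\|\leq a_0:=z^{n+7/8},\qquad w_x\ \text{is $\vartheta$-local},\quad\vartheta=2^{-n-1}\theta .
\end{equation}

\paragraph{One rotation.}
We now show that a local rotation essentially squares the size of $w_x$. Let $A_x=q_x-w_x$ annihilate a subspace $\caL$, and put $t(R)=\sup_x\delta_x(w_x,R)$. Assume that for some $r\geq1$
\begin{equation}\label{eq:hyp}
\|w_x\|\leq a,\qquad t(r)\leq a^2,\qquad\nu:=(6r+1)^d,
\end{equation}
and that $\nu\sqrt a$ is smaller than a suitable absolute constant. Choose $u_y$ supported in $B_r(y)$ with $\|w_y-u_y\|\leq a^2$, and define
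$$
g_y=N_{B_r(y)}^+\,u_y\,p_{B_r(y)},\qquad G_y=g_y-g_y^\dagger,\qquad G=\sum_yG_y .
$$
Then $\|G_y\|\leq4a$. Fix $x$, and let $B=B_{2r}(x)$, $B'=B_{3r}(x)$ and $F=q_xN_B^+\sum_{y\in B}u_y$. The key identity is
\begin{equation}\label{eq:key}
Fp_{B'}=[q_x,G]\,p_{B'} .
\end{equation}
Indeed, for $y\in B$ the vectors in the range of $u_yp_{B'}$ are annihilated by $q_{y'}$ for all $y'\in B'\setminus B_r(y)$. If $x\notin B_r(y)$, the term $y$ therefore does not contribute to $Fp_{B'}$. If $x\in B_r(y)$, then $B_r(y)\subset B$ and $N_B^+u_yp_{B'}=g_yp_{B'}$. So the left side of \eqref{eq:key} is $\sum_{y\in B_r(x)}q_xg_yp_{B'}$. The right side is the same, because $q_xp_{B'}=0$ and $g_y^\dagger p_{B'}=0$ for these $y$.

Now set
\begin{equation}\label{eq:Atilde}
\widetilde A_x=q_xN_B^+\sum_{y\in B}A_y+\big(F-[q_x,G]\big)N_{B'}^+\sum_{y\in B'}A_y .
\end{equation}
This operator annihilates $\caL$. Its first term is $q_x-F+\mathcal{O}(\nu a^2)$. In the second term, $N_{B'}^+\sum_{y\in B'}A_y=1-p_{B'}+\mathcal{O}(\nu a)$, and $F-[q_x,G]=\mathcal{O}(\nu a)$. Using \eqref{eq:key} and then Taylor's formula, we obtain
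$$
\widetilde A_x=q_x-[q_x,G]+\mathcal{O}(\nu^2a^2)=\e^Gq_x\e^{-G}+\mathcal{O}(\nu^2a^2).
$$
Hence $A'_x=\e^{-G}\widetilde A_x\e^G=:q_x-w'_x$ annihilates $\e^{-G}\caL$, and
\begin{equation}\label{eq:size}
\|w'_x\|\leq C\nu^2a^2 .
\end{equation}

We also need the tail $t'(R)$ of $w'_x$. For $O$ supported in $B_\rho(x)$ and an integer $\ell\geq1$,
\begin{equation}\label{eq:LR}
\delta_x(\e^{-G}O\e^G,\rho+2r\ell)\leq2\|O\|\,|B_{\rho+r}(x)|\,(8\nu a)^\ell .
\end{equation}
To prove this, compare the evolution under $G$ with the one that retains only the terms inside $B_{\rho+2r\ell}(x)$. Let $\eta(I,s)\leq2$ be the norm of their difference at time $s$ on operators supported in $I$. As long as all terms meeting $I$ are retained, the Heisenberg equation gives
$$
\eta(I,s)\leq8a\sum_{y:B_r(y)\cap I\neq\emptyset}\int_0^s\eta(B_r(y),s')\,\d s' .
$$
This can be iterated $\ell$ times, which yields \eqref{eq:LR}.

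The right side of \eqref{eq:Atilde} has the form $\sum_{y\in B'}M_yA_y$, with $M_y$ supported in $B'$ and $\|M_y\|\leq2$. Hence $\widetilde A_x$ is within $2\nu t(R)$ of an operator of norm at most $4$ supported in $B_{R+3r}(x)$. For $R\geq3r$ we apply \eqref{eq:LR} with $\ell=\lfloor R/2r\rfloor\geq R/4r$ and $8\nu a\leq\sqrt a$, and get
\begin{equation}\label{eq:tail}
t'(3R)\leq2\nu\,t(R)+8(5R)^d\,a^{R/(8r)} .
\end{equation}

\paragraph{All orders.}
We iterate the rotation, starting from \eqref{eq:start}, with the parameters
$$
\kappa=\frac{\vartheta}{12},\qquad b_k=\Big(\frac32\Big)^k|\log a_0|,\qquad a_k=\e^{-b_k},\qquad\rho_k=(3b_k)^{1/\kappa},\qquad r_k=3^k\rho_k .
$$
Since $3^k\leq b_k^3$, we have $r_k\leq(3b_k)^{2/\kappa}$. In particular $\nu_k=(6r_k+1)^d$ is polynomial in $b_k$. We claim that for small $z$, after $k$ rotations, the operators $w_x$ and their tail $t_k$ satisfy
\begin{equation}\label{eq:ind}
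\|w_x\|\leq a_k,\qquad t_k(3^ks)\leq\e^{b_k-s^\kappa}\quad\text{for }s\geq\rho_k .
\end{equation}
For $k=0$ this follows from \eqref{eq:start}, as $\kappa<\vartheta$. If it holds for $k$, then $t_k(r_k)\leq a_k^2$, so \eqref{eq:hyp} holds with $(a,r)=(a_k,r_k)$. By \eqref{eq:size}, the new norm is at most $C\nu_k^2a_k^2\leq a_{k+1}$. For $s\geq\rho_{k+1}$ we have $s\geq3\rho_k$ and $(s/\rho_k)^{1-\kappa}\geq(3/2)^{11}>48$. Consequently
$$
\frac{b_ks}{8\rho_k}=\frac{s^\kappa}{24}\Big(\frac{s}{\rho_k}\Big)^{1-\kappa}\geq2s^\kappa ,
$$
and \eqref{eq:tail} gives
$$
t_{k+1}(3^{k+1}s)\leq2\nu_k\e^{b_k-s^\kappa}+8(5\cdot3^ks)^d\e^{-2s^\kappa}\leq\e^{b_{k+1}-s^\kappa}.
$$
All these inequalities hold uniformly in $k$ once $b_0$ is large. This proves \eqref{eq:ind}.

Let $G^{(k)}$ be the generator of the $k$-th rotation. In each finite volume the product $U=\e^{G^{(0)}}\e^{G^{(1)}}\cdots$ converges. By \eqref{eq:ind}, $q_xU^\dagger\caL=0$ for all $x$. Therefore the range of
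$$
\caV=\e^\Gamma U\iota
$$
contains every eigenvector of $H$ with energy at most $E_0+1/2$.

It remains to check locality. The unitary $U$ is a unit-time evolution in which $2^{k+1}G^{(k)}$ acts for a time $2^{-k-1}$. The terms of this generator have range $r_k$ and norm at most $2^{k+3}a_k$. That norm is bounded both by $8a_0$ and by $C\exp(-r_k^{\kappa/2}/6)$. So the terms are $\kappa/2$-local, uniformly in $k$, and $\caV$ is quasi-local.

Write $H'=\sum_xH'_x$ with $\theta$-local terms. By (L2), (L1) and Duhamel's formula, $U^\dagger H'_xU-H'_x$ is $\kappa/2$-local and $\tO(a_0)$. Together with \eqref{eq:Hprime} this gives
$$
\caV^\dagger H\caV=\sum_jz^jK_j+\sum_xY''_x,\qquad Y''_x=\iota^\dagger\big(Y'_x+U^\dagger H'_xU-H'_x\big)\iota .
$$
We bound $\delta_x(Y''_x,R)$ by the geometric mean of its two bounds $\tO(z^{n+7/8})$ and $C\e^{-cR^{\kappa/2}}$, giving weight $1/(8n+8)$ to the second. This yields $\|Y''\|_{\kappa/4}\leq Cz^{n+5/8}\leq z^{n+1/2}$. Since $\kappa/4=\theta'$, Proposition~\ref{prop} is proved. \qed

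\subsubsection{The gadgets}

A \emph{gadget} for $K$ is a periodic finite-range Hamiltonian $H_0+\sum_{j\leq n}z^jV_j$ with $K_j=0$ for $j<n$ and $K_n=K+\text{const}$. We pass from an admissible $K$ to \eqref{eq:heis} through finitely many gadgets, each being the target of the next. The second- and third-order mediator gadgets are those of \cite{OT}, and the encoding of a qubit in four spins follows \cite{CM,CMP}. We give the details because we must preserve spin rotations and the sign of the couplings.

Call the Pauli matrices $X_u,Z_u$ of the qubits and the swaps $s_{ij}=2\bS_i\cdot\bS_j+1/2$ \emph{letters}, and call their products \emph{words}. Letters are real symmetric involutions. By Schur--Weyl duality, an admissible $K$ is a periodic sum of terms $c\,(W+W^T)$, with $c$ real and $W$ a word of bounded length and range.

In steps 1--4 we attach a new qubit $w$ to each term that we treat, periodically and at bounded distance from the term. We write $\sigma_w^+=|1\rangle\langle0|$, $\sigma_w^-=|0\rangle\langle1|$ and $\pi_w=|1\rangle\langle1|$, and take $H_0=\sum_w\pi_w$. Terms that we do not treat are put into $V_n$. Exactly one new qubit is excited in each component of $V_1\iota$, so different $w$ contribute additively to \eqref{eq:K2} and \eqref{eq:K3}. In particular,
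\begin{equation}\label{eq:square}
V_1=\sigma_w^+M+\sigma_w^-M^T\quad\text{contributes}\quad-M^TM\quad\text{to }K_2 .
\end{equation}
For symmetric $M$, this $V_1$ is $X_wM$.

\paragraph{Step 1.}
For $c\,(W+W^T)$, use \eqref{eq:square} with $M=\sqrt{|c|}\,(W-\sgn c)$. Apart from single-qubit terms, the gadget contains only terms of the form
$$
\Phi\,E_u(W),\qquad E_u(W)=\sigma_u^+W+\sigma_u^-W^T .
$$
Here $\Phi=1$. For the next step we also allow $\Phi=X_v$, where $v\neq u$ and $W$ acts on neither $u$ nor $v$.

\paragraph{Step 2.}
Let $W=gW'$ with a letter $g$, and put $A=\pi_ug\Phi$ and $B=E_u(W')$. Then
$$
A^2=\pi_u,\qquad B^2=1,\qquad AB+BA=\Phi E_u(W).
$$
So $M=\sqrt{|c|}\,(A-\sgn(c)B)$ and $V_2=|c|\pi_u$ produce $c\,\Phi E_u(W)$. The term $X_wB$ in the gadget has the same form with a shorter word. The term $X_wA$ is a combination of \emph{plain products}, by which we mean products of at most four letters with disjoint supports, at most one of them a swap. After finitely many rounds only plain products remain.

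\paragraph{Step 3.}
Write a plain product of $k\geq3$ letters as $c\,ABQ$, where $A$ and $B$ are qubit letters. Take $n=3$ and
$$
V_1=X_w(A+B)+\tfrac c2\,\pi_wQ,\qquad V_2=2(1+AB),\qquad V_3=-c\,Q .
$$
Since $(A+B)^2=2(1+AB)$, formulas \eqref{eq:K2} and \eqref{eq:K3} give $K_2=0$ and $K_3=c\,ABQ$. The gadget consists of plain products of at most $k-1$ letters. Two rounds leave at most two letters per term.

\paragraph{Step 4.}
For each term $c\,s_{ij}g$, with $g$ a qubit letter or $1$, use $M=-\sqrt{|c|/2}\,(s_{ij}-\sgn(c)g)$. We are left with one- and two-qubit terms made of $X$ and $Z$, and with terms $-\lambda X_ws_{ij}$, $\lambda>0$. There is at most one term of the last kind for each qubit $w$.

\paragraph{Step 5.}
Replace every qubit $u$ by four spins with total spin $\bS_u^{\rm tot}$, and take
$$
H_0=\tfrac12\sum_u(\bS_u^{\rm tot})^2 .
$$
This is an antiferromagnet up to a constant. The kernel of each summand is the two-dimensional space of singlets, and the triplets have energy $1$.

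On the singlets, $s_{12}=s_{34}$, $s_{13}=s_{24}$ and $s_{14}=s_{23}$. The restrictions $\hat s_m$ of $s_{1,m+1}$, $m=1,2,3$, are real reflections, and they sum to zero because $\bS_1\cdot\bS^{\rm tot}$ vanishes there. We identify the singlet space with the qubit in such a way that
$$
\hat s_1=X,\qquad\hat s_{2,3}=-\tfrac12X\pm\tfrac{\sqrt3}2Z .
$$
The vector operators $\bT_m=2(\bS_1+\bS_{m+1})-\bS^{\rm tot}$ map singlets to triplets, and their Cartesian components satisfy
\begin{equation}\label{eq:TT}
\iota^\dagger T_m^aT_l^b\,\iota=\tfrac43\,\delta^{ab}\delta_{ml}\,(1+\hat s_m).
\end{equation}
The factor $\delta^{ab}$ is due to rotation invariance. For $m\neq l$, a double transposition fixes $\bT_m$, reverses $\bT_l$ and acts trivially on the singlets, so the left side vanishes. For $m=l$ we use $(\bS_i+\bS_j)^2=1+s_{ij}$. Now take
$$
V_1=\sum_{\{u,v\}}\sum_{m,l}\alpha^{uv}_{ml}\,\bT_{u,m}\cdot\bT_{v,l}+\sum_w\sqrt{\tfrac34\lambda}\;\bT_{w,1}\cdot(\bS_i+\bS_j)+V^\sharp .
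$$
The first sum runs over the interacting pairs of qubits, and the second over the terms $-\lambda X_ws_{ij}$. The operator $V^\sharp$ consists of multiples of $\bS_u^{\rm tot}\cdot\bS_v^{\rm tot}$ and $\bS_w^{\rm tot}\cdot(\bS_i+\bS_j)$, large enough to make all exchange constants in $V_1$ nonnegative. It has no effect on \eqref{eq:K2}, since $V^\sharp\iota=0$.

We have $\iota^\dagger V_1\iota=0$, and different pairs $\{u,v\}$ and different $w$ lead to orthogonal intermediate states. By \eqref{eq:TT},
$$
-\iota^\dagger V_1H_0^+V_1\iota=-\tfrac83\sum_{\{u,v\}}\sum_{m,l}(\alpha^{uv}_{ml})^2(1+\hat s_{u,m})(1+\hat s_{v,l})-\sum_w\lambda\,(1+X_w)(1+s_{ij}).
$$
Any real combination of $XX,XZ,ZX,ZZ$ is a combination of the $\hat s_m\otimes\hat s_l$. Its coefficients can be made negative by subtracting a common constant, because $\sum_m\hat s_m=0$. This determines $\alpha$.

The unwanted terms $-\lambda s_{ij}$ are cancelled by putting the antiferromagnetic couplings $+\lambda s_{ij}$ into $V_2$. All single-qubit terms are adjusted by putting multiples of $s_{1,m+1}$ into $V_2$. The latter change the couplings within a group of four spins by $\mathcal{O}(z^2)$, so these couplings stay positive. For small $z$ the gadget is therefore a Heisenberg antiferromagnet, up to a constant, and $\mu\equiv\mu_K\pmod4$.

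\subsubsection{The target model}

We need an admissible model with odd $\mu_K$ whose topological order is known to be stable. We use valence bonds with orthogonal labels, in the spirit of \cite{MSP,SPCP}.

On the square lattice, put a qubit on each edge and call its two basis states \emph{on} and \emph{off}. At each vertex put one central spin and one spin for each of the four incident edges. Thus $\mu_K=5$. A vertex is \emph{valid} if an odd number of its edges are on. The central spin and the spins belonging to its off edges are then even in number. We pair them into oriented singlets by a fixed translation invariant rule. The two spins belonging to an on edge are paired into an oriented singlet with each other.

Let $d_v$ project onto the states in which $v$ is valid and carries its prescribed singlets. Let $d_e$ project onto the states in which the edge $e$ is off, or is on and carries its singlet. For a plaquette $\square$, let $d_\square$ be the product of the $d_v$ and $d_e$ of its four corners and four edges.

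On the range of $d_\square$, let $W_\square$ flip the four edge qubits and replace the singlets prescribed by these eight projections with those of the new configuration. Extend it by zero. The old and the new singlets cover the same spins, namely all spins at the four corners except those belonging to outgoing on edges. So $W_\square$ is real, symmetric and $SU(2)$ invariant, and $W_\square^2=d_\square$. The Hamiltonian
\begin{equation}\label{eq:target}
K=\sum_v(1-d_v)+\sum_e(1-d_e)+\sum_\square(1-b_\square),\qquad b_\square=\tfrac12(d_\square+W_\square),
\end{equation}
is admissible.

To solve it, introduce a gate for each vertex and each edge, controlled by the qubits. It rotates the all-up state of the relevant spins into the prescribed singlets, and it is the identity at invalid vertices and off edges. For a fixed qubit configuration the gates act on disjoint spins, so they commute. Conjugation by their product makes $d_v$ and $d_e$ diagonal: they now require validity and that the relevant spins be up. It turns $b_\square$ into $d_\square(1+X_\square)/2$, where $X_\square$ flips the four qubits and commutes with $d_\square$.

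In this frame $b_\square$ commutes with every $d_v$ and $d_e$, since each of them is either a factor of $d_\square$ or independent of the flipped qubits. It follows that
$$
b_\square b_{\square'}=\tfrac14\,d_\square d_{\square'}(1+X_\square)(1+X_{\square'})=b_{\square'}b_\square .
$$
So $K$ is a sum of commuting projections. If all its terms in a ball vanish on a state, then in a slightly smaller ball all spins are up, all vertices are valid and all $X_\square=1$. For even $L$, flipping the qubits of a perfect matching turns these conditions into those of the toric code \cite{Kitaev03}. Hence $\ker K$ is four-dimensional, and it is the image of the toric code ground space under a quasi-local isometry.

Moreover, $K$ inherits the following two properties, the second from the toric code.
\begin{enumerate}
\item[(S1)] $K$ is frustration free, and $K$ and its restrictions to balls have gap at least $1$.
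\item[(S2)] There is $\ell_0$ such that, for every $O$ supported in a ball of radius $r\leq L/4$, the ground state projection $P$ of the concentric ball of radius $r+\ell_0$ satisfies $POP\in\mathbb{C}P$.
\end{enumerate}

\subsubsection{Proof of the theorems}

For Theorem~\ref{thm:sim}, let $K^{(0)}=K$. For $j=1,\dots,J$, let $K^{(j)}$ be the next gadget in the chain, built for $K^{(j-1)}$, taken at $z=z_j$ and multiplied by $z_j^{-n_j}$. The number $J$ and the orders $n_j\in\{2,3\}$ can be fixed in terms of the length of the words in $K$, before the $z_j$ are chosen. Put $\theta_J=1$ and $\theta_{j-1}=2^{-n_j}\theta_j/96$.

Suppose that $z_j$ is below the threshold of Proposition~\ref{prop} and that $\|Y^{(j)}\|_{\theta_j}\leq z_j$. Then $K^{(j)}+Y^{(j)}$ simulates $K^{(j-1)}+Y^{(j-1)}$ up to energy $z_j^{-n_j}/2$, with $\|Y^{(j-1)}\|_{\theta_{j-1}}\leq\sqrt{z_j}$.

We choose $z_1,z_2,\dots$ in this order. Each is below its threshold, and $z_1\leq\min(\zeta^2,1/(2\Delta),1)$ and $z_{j+1}\leq z_j^2$. We also take $z_J$ small enough for the couplings in step 5 to be positive. None of these choices depends on $L$. Starting from the antiferromagnet $K^{(J)}$ with $Y^{(J)}=0$ and composing the simulations proves Theorem~\ref{thm:sim} with $\theta=\theta_0$. \qed

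For Theorem~\ref{thm:liquid} we use the stability theorem of Michalakis and Zwolak \cite[Thm.~1]{MZ} in the following special case. Let $K$ have finite range and satisfy (S1) and (S2), and let $\theta>0$. Then there is $\zeta>0$ such that, for large $L$ and $\|Y\|_\theta\leq\zeta$, the lowest $\dim\ker K$ eigenvalues of $K+Y$ lie in an interval of length $o(1)$ and are separated from the others by at least $1/2$.

Apply Theorem~\ref{thm:sim} to \eqref{eq:target}, with this $\zeta$ and $\Delta=2$. The resulting antiferromagnet has odd $\mu$, and its four lowest eigenvalues are separated from the rest by at least $1/2$.

The gap stays open along the path $K+sY$, $0\leq s\leq1$. The spectral flow \cite{HW,BMNS} therefore maps $\ker K$ onto the low-lying subspace of $K+Y$. Up to a constant factor, its generator is $\int\d t\,f(t)\,\e^{it(K+sY)}Y\e^{-it(K+sY)}$, whose terms are $\theta/2$-local by the estimate we used for $\mathcal{I}_\alpha$. Composing the isometries proves (ii).

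Let $P_\caG$ project onto $\caG$ and put $\langle O\rangle=\mathrm{Tr}(P_\caG O)/4$. By (ii) and (L2), a local observable $O$ pulls back to an operator within $C\e^{-cL^\theta}$ of one supported in a ball of radius $L/8$, for some new $c,\theta>0$. Operators in such a ball do not distinguish the ground states of the toric code. Hence
\begin{equation}\label{eq:indist}
\|P_\caG OP_\caG-\langle O\rangle P_\caG\|\leq C\e^{-cL^\theta}.
\end{equation}
Summing \eqref{eq:indist} over the terms of $H$, and decreasing $c$, completes the proof of (i).

Finally, $\caG$ is a spectral subspace of \eqref{eq:heis}, so the state $\langle\cdot\rangle$ has all the symmetries of the Hamiltonian. In particular $\langle\bS_i\rangle=0$. By \eqref{eq:indist}, each component of the total spin has norm less than $1/2$ on $\caG$ for large $L$, and so it vanishes there. This proves (iii). \qed

\subsection{Other phases}

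The proof of the gap used only that the target is admissible and satisfies (S1) and (S2). The ground space of any such model, in any dimension, is therefore realized by a gapped Heisenberg antiferromagnet, up to a quasi-local isometry. This includes Kitaev's non-abelian quantum double models \cite{Kitaev03}, whose terms are real commuting projections and for which local indistinguishability was proved in \cite{Cui}. One only has to embed each site in qubits and penalize the unused states. Two-body isotropic exchange can thus produce non-abelian topological order as well.

For a gapless or unstable target, Theorem~\ref{thm:sim} still identifies the low-lying spectrum of the antiferromagnet exactly with that of $K+Y$. It makes no claim that $K+Y$ and $K$ are in the same phase.

\subsection{Conclusion}

We have shown that a two-body spin-$1/2$ Heisenberg antiferromagnet with an odd number of spins per cell can be a gapped topological spin liquid. The proof uses the quasi-local inverse of \cite{BDF} to derive exact constraints on low-lying states, and a convergent sequence of local rotations to turn them into on-site constraints. As a result, perturbative gadgets with couplings of fixed size preserve the gap and the phase of a stable target. We have not tried to reduce the unit cell or the hierarchy of couplings. Whether equal couplings on a simple lattice suffice remains open.

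\end{document}
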